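# Optimal decompositions of semi-algebraic arrangements, and overlays of envelopes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an arrangement of $n$ semi-algebraic sets of constant complexity in $\mathbb R^d$ can be partitioned into $O(n^d)$ cells of constant complexity, and that it has $(1/r)$-cuttings of size $O(r^d)$. Both bounds are optimal. We then prove that the overlay of any fixed number of minimization diagrams of $n$ semi-algebraic $d$-variate functions can be partitioned into $n^d(\log n)^{O(1)}$ such cells. This proves the overlay conjecture in every dimension. It also replaces the factor $n^\varepsilon$ in the Halperin–Sharir and Sharir bounds for lower envelopes by a polylogarithm.

## 1. Introduction

Exact motion planning, like much of computational geometry, relies on cutting an arrangement of surfaces into pieces of constant complexity. In their study of moving a polytope through a window, Halperin, Sharir and Yehuda [HSY, §8] note that the six-dimensional free space has complexity $O(n^6)$, while the general machinery takes time $O(n^{8+\varepsilon})$. They avoid this loss by a special analysis that tracks four extreme edges of the polytope at once. Two general problems lie behind this:

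1. How many simple pieces are needed to decompose an arrangement?
2. How many are needed to track several minima at once?

We answer the first up to a constant factor and the second up to a polylogarithmic factor.

### Definitions

A subset of $\mathbb R^d$ has *complexity at most $b$* if it is defined by a Boolean combination of sign conditions on at most $b$ polynomials of degree at most $b$. Throughout, $d,b\ge1$ are fixed. A set is *simple* if its complexity is bounded by a constant depending only on $d$ and $b$. A *cell* is a simple set homeomorphic to $(0,1)^j$ for some $0\le j\le d$. A set $S$ *crosses* $\tau$ if $\tau$ meets both $S$ and its complement.

A *function of complexity at most $b$* is a partial function $\mathbb R^d\to\mathbb R$ whose graph has complexity at most $b$. We give it the value $+\infty$ outside its domain. Suppose that functions $f_i$ are divided into $k$ classes, and let $M_l(x)$ be the set of indices minimizing $f_i(x)$ within class $l$. The faces of the *overlay* of the $k$ minimization diagrams are the maximal connected sets on which $(M_1,\dots,M_k)$ is constant. For $k=1$ this is the minimization diagram, the projection of the lower envelope.

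### Previous results

**Decompositions.** The standard construction is vertical decomposition. It has $O(n^2)$ cells in the plane. Chazelle, Edelsbrunner, Guibas and Sharir [CEGS] proved a bound slightly above $n^{2d-3}$ for $d\ge3$. Koltun [K] improved this to $O(n^{2d-4+\varepsilon})$ for $d\ge4$, which remains the best bound for that construction [AES]. Optimal cuttings were known for hyperplanes [CF] and in the plane.

Polynomial partitioning [G] has the right number of regions, but their degree grows with their number. Iterating partitions of constant degree gives exponent $d+\varepsilon$, with degrees that grow as $\varepsilon\to0$ [AAEZ]. As [AES] points out, it has not given improved bounds for substructures such as envelopes.

**Envelopes and overlays.** A lower envelope of $n$ $d$-variate functions has complexity $O(n^{d+\varepsilon})$, by Halperin and Sharir [HS] for $d=2$ and Sharir [Sh] in general. The overlay conjecture asserts the same bound for the overlay of two minimization diagrams. It was proved for $d=2$ by Agarwal, Schwarzkopf and Sharir [ASS], and for $d=3$ by Koltun and Sharir [KS]. For $d\ge4$ it was known in special cases, such as piecewise linear functions [KW]. A decomposition of even one minimization diagram into $O(n^{d+\varepsilon})$ cells was known only for $d\le3$. The case $d=3$ is a recent theorem of Agarwal, Ezra and Sharir [AES].

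### New results

No general position or continuity assumptions are made.

**Theorem A (decomposition).** Given $n\ge1$ sets of complexity at most $b$ in $\mathbb R^d$, there is a partition of $\mathbb R^d$ into $O(n^d)$ cells, none crossed by any of the sets.

**Theorem B (cuttings).** Give finitely many sets of complexity at most $b$ nonnegative weights of total $1$. For every $r\ge1$, there is a partition of $\mathbb R^d$ into $O(r^d)$ cells, each crossed by sets of total weight at most $1/r$.

**Theorem C (envelopes and overlays).** Fix $k$. Given $n\ge2$ functions of complexity at most $b$ on $\mathbb R^d$, divided into $k$ classes, there is a partition of $\mathbb R^d$ into $O(n^d\log^C n)$ cells on each of which $M_1,\dots,M_k$ are constant. Here $C=C(d,b)$. In particular, the overlay has $O(n^d\log^C n)$ faces.

Hyperplanes in general position show that Theorems A and B are optimal. The exponent $d$ in Theorem C is optimal: take the zero function and the squared distances to such hyperplanes. The extra factor cannot be removed entirely, already for $d=1$ [WS].

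**Theorem D (algorithms).** For every $\varepsilon>0$, partitions as in Theorems A and C, but with $O(n^{d+\varepsilon})$ cells, can be computed in expected time $O(n^{d+\varepsilon})$. The complexity of the cells is independent of $\varepsilon$. Within the same bound, one can build a structure that returns an element of each nonempty $M_l(x)$ in $O(\log n)$ time per query point $x$.

Theorem D uses the usual real RAM, in which semi-algebraic problems of constant size take constant time.

Our partitions are not vertical decompositions, and they need not be cell complexes. We make no claim about the size of the vertical decomposition itself.

### Method

We first make the polynomials linear, as in [AM], so that $\mathbb R^d$ becomes a $d$-dimensional set $X$ in a hyperplane arrangement. We put a pseudometric on the complement of the hyperplanes. Its small balls are comparable to cones with boundedly many facets, and balls around separated points have bounded overlap. A rank argument shows that $X$ contains only $O(n^d)$ separated points. This gives Theorem A, and random sampling gives Theorem B. For Theorem C we find weights on *pairs* of functions such that any cutting for these weights leaves few relevant functions in each cell.

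The pseudometric is suggested by tropical linear spaces [Sp]. The use of powers together with a dimension count follows Alon [Al] and Barvinok [Ba]. Section 4 adapts the exponential decay method of [CF, AMS].

### Standard facts

We use the minimax theorem and the following facts.

* **(F1) Quantifier elimination** [BPR]. A first-order formula of bounded size, involving sets of bounded complexity, defines a set of bounded complexity.
* **(F2) Cylindrical decomposition** [BPR]. Given $m\ge2$ simple sets, one can partition $\mathbb R^d$, in time $m^{O(1)}$, into $m^{O(1)}$ cells that they do not cross. In particular, each simple set is a disjoint union of $O(1)$ cells.
* **(F3) The $\varepsilon$-net theorem** [HW; M, Ch. 10]. Consider a family of ranges defined by a semi-algebraic relation of bounded complexity, and a finitely supported probability distribution. For $s\ge2$, with probability at least $1/2$, a sample of $O(s\log s)$ independent elements meets every range of measure at least $1/s$.

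Sets and functions of bounded complexity are specified by boundedly many real parameters. By (F1), we may therefore apply (F3) to relations such as "$S$ crosses $\tau$".

## 2. A pseudometric on the complement of a hyperplane arrangement

Let $K$ be an ordered field. We need this generality only to handle degeneracies, and the reader may think of $K=\mathbb R$. Let $D\ge2$, and let $F$ be a finite set of linear forms spanning the dual of $K^D$. Put
$$\Omega_F=\{y\in K^D: f(y)\ne0\text{ for all }f\in F\}.$$

For a tuple $B=(g_1,\dots,g_D)\in F^D$, let $\det B$ be the determinant of its coefficient matrix. For $y\in\Omega_F$ define
$$\varphi_B(y)=\frac{\det B}{g_1(y)\cdots g_D(y)},\qquad
\Phi(y)=\max_B|\varphi_B(y)|>0,\qquad
p_B(y)=\frac{|\varphi_B(y)|}{\Phi(y)}\in[0,1].$$
Set $\rho_F(y,z)=1$ if some $f\in F$ has opposite signs at $y$ and $z$. Otherwise set
$$\rho_F(y,z)=\max_B|p_B(y)-p_B(z)|.$$
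This is a $K$-valued pseudometric, being the maximum of two pseudometrics. We write $\mathrm{Ball}_F(x,s)$ for its closed balls. A set is *$\delta$-separated* if all its pairwise distances exceed $\delta$.

### 2.1 Coordinates at a point

Fix $x\in\Omega_F$ and choose $B=(g_1,\dots,g_D)$ with $p_B(x)=1$. The forms $t_j(y)=g_j(y)/g_j(x)$ are a basis, and $t_j(x)=1$. Write each $f\in F$ as $f=\sum_j c_{fj}t_j$, and put
$$A_{fj}(y)=\frac{c_{fj}t_j(y)}{f(y)},\qquad\text{so that}\quad \sum_jA_{fj}(y)=1.$$
For any $B'=(f_1,\dots,f_D)$, multilinearity of the determinant gives
$$\frac{\varphi_{B'}(y)}{\varphi_B(y)}=\det\big(A_{f_ij}(y)\big)_{i,j}.\tag{1}$$
Let $B[j\to f]$ be $B$ with its $j$th entry replaced by $f$. A special case of (1) is
$$|A_{fj}(y)|=\frac{p_{B[j\to f]}(y)}{p_B(y)}.\tag{2}$$

The *type* of $f$ is the least $j$ maximizing $|c_{fj}|$. In particular, $g_j$ has type $j$. For $i\neq j$, let
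$$m_{ij}=\max\{|c_{fi}/c_{fj}|: f\text{ has type }j\}\in[0,1],$$
and choose a form $f_{ij}$ of type $j$ attaining this maximum. Define
$$u_{ij}(y)=m_{ij}\frac{t_i(y)}{t_j(y)},\qquad B_{ij}=B[j\to f_{ij}].$$
Among the numbers $A_{f_{ij}1}(x),\dots,A_{f_{ij}D}(x)$, which sum to $1$, the $j$th has the largest absolute value. Hence (2) gives
$$p_{B_{ij}}(x)\ge\frac1D,\qquad
|u_{ij}(y)|=\frac{p_{B[i\to f_{ij}]}(y)}{p_{B_{ij}}(y)}.\tag{3}$$

Every form $f$ of type $j$ can be written as
$$f=c_{fj}\,t_j\,h_f,\qquad h_f=1+\sum_{i\ne j}\beta_{fi}u_{ij},\qquad|\beta_{fi}|\le1.\tag{4}$$
Here $\beta_{fi}=c_{fi}/(c_{fj}m_{ij})$, or $0$ if $m_{ij}=0$. Consequently
$$A_{fj}=1/h_f,\qquad A_{fi}=\beta_{fi}u_{ij}/h_f\quad(i\ne j).\tag{5}$$

Thus the $D(D-1)$ quantities $u_{ij}$ control all the forms at once. The next lemma makes this quantitative. Put $L=8D^2D!\,3^{D-1}$.

**Lemma 1.** Let $T\ge1$, let $0\le s\le1/(2DT)$, and let $y\in\Omega_F$ satisfy $p_B(y)\ge1/T$. Suppose that $z\in K^D$ satisfies
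$$t_j(z)t_j(y)>0\ \text{ for all }j,\qquad |u_{ij}(z)-u_{ij}(y)|\le s\ \text{ for all }i\ne j.$$
Then $z\in\Omega_F$ and $\rho_F(y,z)\le LT^{D+1}s$.

*Proof.* By (2), all $|A_{fi}(y)|\le T$. So $|h_f(y)|\ge1/T$ by (5). By (4),
$$|h_f(z)-h_f(y)|\le Ds\le 1/(2T).$$
Thus $|h_f(z)|\ge1/(2T)$, and $f$ has the same nonzero sign at $y$ and $z$.

By (5), each entry $A=A_{fi}$ has the form $a/h_f$ with $|a(z)-a(y)|\le s$. Therefore
$$|A(z)-A(y)|=\frac{|a(z)-a(y)+A(y)(h_f(y)-h_f(z))|}{|h_f(z)|}\le4DT^2s\le2T.$$
All entries at $y$ and $z$ are thus at most $3T$ in absolute value. Each determinant in (1) therefore changes by at most
$$D!\cdot D\cdot(3T)^{D-1}\cdot4DT^2s=\tfrac12LT^{D+1}s.$$

The vector $v=(|\varphi_{B'}/\varphi_B|)_{B'}$ has sup norm at least $1$, and $(p_{B'})_{B'}=v/\|v\|_\infty$. Normalization is $2$-Lipschitz on vectors of norm at least $1$. ∎

### 2.2 Balls are comparable to simple cones

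Define
$$Q(x,s)=\{z:\ t_j(z)>0\ \text{for all }j,\quad m_{ij}|t_i(z)-t_j(z)|\le s\,t_j(z)\ \text{for all }i\ne j\}.$$
This cone is given by at most $2D^2$ linear inequalities. Let $W(x)\subseteq F$ consist of the forms $g_j$ and $f_{ij}$, so that $|W(x)|\le D^2$. Put $\delta_0=1/(2D)$ and $\Lambda=L^2$.

**Lemma 2.**

(a) For $0\le s\le\delta_0$,
$$\mathrm{Ball}_F(x,s/L)\subseteq Q(x,s)\subseteq\mathrm{Ball}_F(x,Ls).$$

(b) If $W(x)\subseteq F'\subseteq F$, then for every $y\in\Omega_F$,
$$\Lambda^{-1}\rho_F(x,y)\le\rho_{F'}(x,y)\le\Lambda\rho_F(x,y).$$

*Proof.* (a) The second inclusion is Lemma 1 with $y=x$ and $T=1$.

For the first, let $\sigma=\rho_F(x,z)\le s/L$. Since $\sigma<1$, all $t_j(z)$ are positive. By (3), at both $x$ and $z$ we have $u_{ij}=P/P'$, where $P=p_{B[i\to f_{ij}]}$ and $P'=p_{B_{ij}}$. Also $P'(z)\ge1/D-\sigma\ge1/(2D)$ and $u_{ij}(x)=m_{ij}\le1$. Hence
$$|u_{ij}(z)-u_{ij}(x)|=\frac{|P(z)-P(x)+u_{ij}(x)(P'(x)-P'(z))|}{P'(z)}\le4D\sigma\le s.$$
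So $z\in Q(x,s)$.

(b) The same $B$ and $f_{ij}$ are admissible choices for $F'$, and they give the same cones. So (a) holds for both pseudometrics, with these cones. Let $\sigma$ be one of the two distances from $x$ to $y$. If $L\sigma\le\delta_0$, then $y\in Q(x,L\sigma)$, so the other distance is at most $L^2\sigma$. Otherwise $L^2\sigma>1$, and the same bound is trivial. ∎

### 2.3 Counting separated points

Let $\ell=D(D-1)+1$, and define the product of $\ell$ factors
$$\psi_x(y)=p_B(y)\prod_{i\ne j}p_{B_{ij}}(y).$$
By (3), $\psi_x(x)\ge D^{-\ell}$. Fix a rational $\delta\in(0,1)$ and put $a=(D+2)D(D-1)$. Constants in this subsection depend only on $D$ and $\delta$.

**Lemma 3.** Let $N\subseteq\Omega_F$ be $\delta$-separated, and let $T$ be a positive integer. There are $O(T^a)$ points $y\in N$ at which every factor of $\psi_x(y)$ is at least $1/T$. In particular:

(a) $O(T^a)$ points of $N$ satisfy $\psi_x(y)\ge1/T$;

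(b) $O(1)$ points of $N$ lie in $\mathrm{Ball}_F(x,\delta_0)$.

*Proof.* At such a point, all $|u_{ij}(y)|\le T$ by (3). Cover the cube $[-T,T]^{D(D-1)}$ by $O(T^a)$ boxes of side $s=\delta/(LT^{D+1})$. Classify the points by a box containing $(u_{ij}(y))$ and by the signs of $t_1(y),\dots,t_D(y)$. By Lemma 1, two points in the same class are at distance at most $\delta$. So each class contains at most one point of $N$.

Part (a) follows because all factors are at most $1$. For (b), every factor is at least $1/D-\delta_0=1/(2D)$ on the ball. ∎

For $X\subseteq K^D$, let $H_X(m)$ be the dimension of the space of functions on $X$ given by homogeneous polynomials of degree $m$ over $K$.

**Proposition 4.** There is an integer $\lambda=\lambda(D)$ such that, for every $X\subseteq\Omega_F$, every $\delta$-separated subset of $X$ has size
$$O\big(H_X(\lambda(|F|-D))\big).$$

*Proof.* It suffices to consider a finite nonempty $\delta$-separated set $N\subseteq X$. Make the choices of §2.1 at each $x\in N$. Fix an even integer $q>a$, and form the $N\times N$ matrix
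$$M_{xy}=\psi_x(y)^q.$$
Its entries lie in $[0,1]$, and its diagonal entries are at least $D^{-\ell q}$.

*The rank is large.* In row $x$, group the entries by $2^{-j}\le\psi_x(y)\le2^{1-j}$, for $1\le j\le|N|$. By Lemma 3(a), the row sum is at most
$$\sum_{j=1}^{|N|}O(2^{aj})\,2^{(1-j)q}+|N|\,2^{-|N|}=O(1).$$
Hence $\sum_{x,y}M_{xy}^2=O(|N|)$.

Over any ordered field,
$$(\operatorname{tr}M)^2\le\operatorname{rank}(M)\sum_{x,y}M_{xy}^2.$$
Indeed, let $P$ be the orthogonal projection onto the column space of $M$. Then $\operatorname{tr}M=\operatorname{tr}(PM)$ and $\sum P_{xy}^2=\operatorname{rank}M$, so the inequality is Cauchy–Schwarz. Since $\operatorname{tr}M\ge D^{-\ell q}|N|$, we obtain $|N|=O(\operatorname{rank}M)$.

*The rank is small.* Let $\Pi=\prod_{f\in F}f$ and $\lambda=\ell q$. A tuple $B'$ with nonzero determinant has distinct entries, so $\Pi\varphi_{B'}$ is a homogeneous polynomial of degree $|F|-D$. Multiply column $y$ of $M$ by the nonzero scalar $(\Pi(y)\Phi(y))^\lambda$. Since $q$ is even, row $x$ becomes the restriction to $N$ of
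$$\Big(\Pi\varphi_B\cdot\prod_{i\ne j}(\Pi\varphi_{B_{ij}})\Big)^q,$$
where $B$ and $B_{ij}$ are the tuples chosen at $x$. This is a homogeneous polynomial of degree $\lambda(|F|-D)$. So $\operatorname{rank}M\le H_X(\lambda(|F|-D))$. ∎

## 3. Proof of Theorem A

Let $K=\mathbb R(\omega)$, ordered so that $\omega$ is positive and smaller than every positive real. Let $D=\binom{d+b}{d}$. Map each point of $\mathbb R^d$ to the vector $(y_1,\dots,y_D)$ of its monomials of degree at most $b$, with $y_1=1$. We identify $\mathbb R^d$ with its image $X\subset K^D$. A homogeneous polynomial of degree $m$ restricts on $X$ to a $d$-variate polynomial of degree at most $bm$. Hence
$$H_X(m)\le\binom{bm+d}{d}.\tag{6}$$

A real polynomial $P$ of degree at most $b$ gives two linear forms on $K^D$, corresponding to $P+\omega$ and $P-\omega$. We call these *basic forms*. They vanish nowhere on $X$, and are positive exactly on $\{P\ge0\}$ and $\{P>0\}$ respectively. Their signs therefore determine the sign of $P$.

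The set $F_0=\{y_1,\ y_2+\omega y_1,\dots,y_D+\omega y_1\}$ is a basis of forms, and its members also vanish nowhere on $X$.

Every linear inequality over $K$ defines a simple subset of $X$. To see this, clear positive denominators and write the linear form on $X$ as $\sum_j\omega^jP_j$, with real polynomials $P_j$ of degree at most $b$. Its sign at a point is the sign of the first $P_j$ that is nonzero there. A polynomial in the span of its predecessors can never be that first one. Deleting all such polynomials leaves at most $D$.

From now on fix
$$\delta=\frac{\delta_0}{6\Lambda^3}.$$

**Proposition 5.** Let $F\supseteq F_0$ be a finite set of forms that vanish nowhere on $X$. There are a $\delta$-separated set $N(F)\subseteq X$ of size $O(|F|^d)$ and a partition of $X$ into simple, possibly empty, sets
$$E_x^F\subseteq\mathrm{Ball}_F(x,\Lambda\delta),\qquad x\in N(F).$$
Every form of $F$ has constant sign on each part.

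*Proof.* By Proposition 4 and (6), every $\delta$-separated subset of $X$ has size $O(|F|^d)$. Choose a maximal one, $N(F)$, and order it. Put $Q_x=X\cap Q(x,L\delta)$. This is a simple set, and Lemma 2(a) gives
$$X\cap\mathrm{Ball}_F(x,\delta)\subseteq Q_x\subseteq\mathrm{Ball}_F(x,\Lambda\delta).$$
By maximality, the sets $Q_x$ cover $X$. Define
$$E_x^F=Q_x\setminus\bigcup_{x'<x}Q_{x'}.$$
If $Q_{x'}$ meets $Q_x$, then $\rho_F(x,x')\le2\Lambda\delta\le\delta_0$. By Lemma 3(b), only $O(1)$ of the subtracted sets matter. So $E_x^F$ is simple. Signs are constant on it because $\Lambda\delta<1$. ∎

To prove Theorem A, let $F$ consist of $F_0$ and the at most $2bn$ basic forms of the defining polynomials. Apply Proposition 5, and split each part into $O(1)$ cells by (F2). ∎

## 4. Proof of Theorem B

Say that a basic form *crosses* $E\subseteq X$ if its sign is not constant on $E$. Divide the weight of each input set equally among its at most $2b$ basic forms. If a set crosses $E$, then one of its basic forms does. After replacing $r$ by $2br$, it therefore suffices to prove the theorem for a finite set $G$ of basic forms, with weights $w(g)$ of total $1$. Write $w(E)$ for the total weight of the forms crossing $E$.

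**A weak bound.** For any such weighted family and any $t\ge2$, there is a partition into $O(t^{2d})$ cells, each crossed by at most a $1/t$ fraction of the weight. Indeed, use (F3) to choose $O(t\log t)$ forms meeting every range $\{g:g\text{ crosses }\tau\}$ of weight at least $1/t$. Here $\tau$ runs over all sets of the complexity supplied by Theorem A. Then apply Theorem A to the sample.

**The first partition.** For each $F$ with $F_0\subseteq F\subseteq F_0\cup G$, fix the objects of Proposition 5 and the sets $W(x)$ for $x\in N(F)$.

Independently for each $g\in G$, take a Poisson number of copies of $g$, with mean $rw(g)$. Let $R$ consist of $F_0$ and the forms with at least one copy. The total number of copies is Poisson with mean $r\ge1$, so $\mathbb E|R|^d=O(r^d)$.

For an integer $t\ge1$, call $x\in N(R)$ *$t$-heavy* if $w(E_x^R)\ge t/r$. Let $Y_t$ be the number of $t$-heavy points.

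**Lemma 6.** $\mathbb E\,Y_t=O(r^d\,t^{D^2}e^{-t})$.

*Proof.* Mark each copy independently with probability $1/t$. Let $R'\subseteq R$ consist of $F_0$ and the forms with a marked copy. Call $x\in N(R)$ *retained* if it is $t$-heavy and $W(x)\subseteq R'$. Since $|W(x)|\le D^2$,
$$\mathbb E[\text{number of retained points}]\ge t^{-D^2}\,\mathbb E\,Y_t.\tag{7}$$

A *cluster* is a nonempty set $Z\subseteq N(R')$ of $\rho_{R'}$-diameter at most $\delta_0$. Put $V(Z)=\bigcup_{z\in Z}E_z^{R'}$. The clusters depend only on $R'$, and by Lemma 3(b) there are $O(|N(R')|)=O(|R'|^d)$ of them. Call a cluster *exceptional* if $w(V(Z))\ge t/r$ but no form of $R$ crosses $V(Z)$.

The numbers of unmarked copies are independent Poisson variables with means $(1-1/t)rw(g)$, and they are independent of $R'$. Given $R'$, each cluster is therefore exceptional with probability at most $e^{-(1-1/t)t}=e^{1-t}$. Hence
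$$\mathbb E[\text{number of exceptional clusters}]=O(r^de^{-t}).\tag{8}$$

Let $x$ be retained, and put
$$Z_x=\{z\in N(R'):E_z^{R'}\cap E_x^R\ne\emptyset\}.$$
The set $V(Z_x)$ contains $E_x^R$, which is nonempty because $x$ is heavy. By Lemma 2(b), $E_x^R\subseteq\mathrm{Ball}_{R'}(x,\Lambda^2\delta)$. The triangle inequality then gives
$$Z_x\subseteq\mathrm{Ball}_{R'}(x,2\Lambda^2\delta),\qquad
V(Z_x)\subseteq\mathrm{Ball}_{R'}(x,3\Lambda^2\delta).$$
The first inclusion shows that $Z_x$ is a cluster. The second, with the other inequality of Lemma 2(b), gives
$$V(Z_x)\subseteq\mathrm{Ball}_R(x,3\Lambda^3\delta)=\mathrm{Ball}_R(x,\delta_0/2).\tag{9}$$
So no form of $R$ crosses $V(Z_x)$, while $w(V(Z_x))\ge w(E_x^R)\ge t/r$. Thus $Z_x$ is exceptional.

If two retained points satisfy $Z_x=Z_{x'}$, then (9) gives $\rho_R(x,x')\le\delta_0$. By Lemma 3(b), each exceptional cluster arises from $O(1)$ retained points. The lemma now follows from (7) and (8). ∎

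**Refinement.** Keep each part $E=E_x^R$ with $w(E)<1/r$. For any other part, put $t=\lfloor rw(E)\rfloor\ge1$. Apply the weak bound, with parameter $t+1$, to the forms crossing $E$, and intersect the resulting cells with $E$. This gives $O((t+1)^{2d})$ simple sets, each crossed by weight at most $w(E)/(t+1)<1/r$.

By Lemma 6, the expected total number of sets is
$$O\Big(\mathbb E|R|^d+\sum_{t\ge1}(t+1)^{2d}\,\mathbb E\,Y_t\Big)=O(r^d).$$
Choose an outcome attaining this bound, and split each set by (F2). ∎

## 5. Proof of Theorem C

A *pair* will mean two distinct indices in the same class. A pair $\{i,j\}$ *splits* $\tau$ if the comparison between $f_i$ and $f_j$, namely $<$, $=$ or $>$, is not constant on $\tau$. Equivalently, one of the simple sets $\{f_i<f_j\}$ and $\{f_j<f_i\}$ crosses $\tau$.

Call an index $i$ of class $l$ *essential* on a nonempty set $\tau$ if

* $i\in M_l(x)$ for some $x\in\tau$, and
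* no smaller index $j$ of class $l$ has $f_j=f_i$ throughout $\tau$.

Let $U(\tau)$ be the set of essential indices. It has two properties.

**(U1)** Every pair contained in $U(\tau)$ splits $\tau$. Indeed, a constant strict comparison would prevent one index from being a minimizer, and constant equality would exclude the larger index.

**(U2)** For $x\in\tau$, the set $M_l(x)$ consists of the minimizers at $x$ among the essential indices of class $l$, together with the indices of that class whose functions agree with one of these throughout $\tau$. Indeed, if $i\in M_l(x)$, then the least index in its class that agrees with it throughout $\tau$ is essential.

By (U2), inside $\tau$ it is enough to solve the problem for the essential functions.

**Lemma 7.** There are constants $\gamma\in(0,1)$ and $C_1\ge1$ depending on $d,b$, and a constant $m_*\ge3$ depending also on $k$, with the following property. For every real $m\ge m_*$ and every family of at most $m$ functions of complexity at most $b$ in $k$ classes, $\mathbb R^d$ can be partitioned into at most $C_1m^{\gamma d}$ cells $\tau$, each satisfying
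$$|U(\tau)|\le m^{1-\gamma}.$$

*Proof.* If there are no pairs, then there are at most $k$ functions, and the claim is trivial for large $m_*$. So assume that there is a pair.

Let $c$ bound the complexity of the cells that Theorem B produces for sets of the form $\{f_i<f_j\}$. It does not depend on the weights or on $r$. Let $\mathcal T$ be the family of all nonempty sets of complexity at most $c$.

Apply (F3), with $s=2$, to the ranges $\{\tau\in\mathcal T: e\text{ does not split }\tau\}$, one for each pair $e$. This gives an integer $q=q(d,b)\ge2$ with the following property.

> $(*)$ Suppose that, under a finitely supported distribution on $\mathcal T$, each pair splits $\tau$ with probability at most $1/2$. Then, with probability at least $1/2$, no pair splits all of $q$ independent samples.

*Step 1: a bound on average.* Let $\mu$ be any finitely supported distribution on $\mathcal T$. Put
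$$\alpha_i=\Pr_{\tau\sim\mu}[i\in U(\tau)],\qquad
\beta=\max_e\Pr_{\tau\sim\mu}[e\text{ splits }\tau],\qquad
J=\{i:\alpha_i>2\beta\}.$$
Draw $\tau_1,\dots,\tau_q$ independently from $\mu$. Let $\mathcal E_i$ be the event that $i$ is essential on all of them and that no pair splits all of them.

Let $i\in J$. Under $\mu$ conditioned on $i\in U(\tau)$, each pair splits $\tau$ with probability at most $\beta/\alpha_i<1/2$. So $(*)$ gives
$$\Pr[\mathcal E_i]\ge\alpha_i^q/2.$$

If $i\ne j$ lie in the same class, then $\mathcal E_i$ and $\mathcal E_j$ are disjoint. For if both occurred, (U1) would show that $\{i,j\}$ splits every sample. Hence
$$\sum_{i\in J}\alpha_i^q\le2k.$$
By Hölder's inequality, $\sum_{i\in J}\alpha_i\le\Delta$, where $\Delta=(2k)^{1/q}m^{1-1/q}$. Therefore
$$\mathbb E_{\tau\sim\mu}|U(\tau)|=\sum_i\alpha_i\le2m\beta+\Delta.\tag{10}$$

*Step 2: weights on pairs.* Consider the zero-sum game in which the maximizer chooses $\tau\in\mathcal T$, the minimizer chooses a pair $e$, and the payoff is
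$$|U(\tau)|-2m\cdot\mathbf 1[e\text{ splits }\tau].$$
The payoff matrix has only finitely many distinct rows. By (10), every mixed strategy of the maximizer has a response with expected payoff at most $\Delta$. The minimax theorem gives a distribution $\nu$ on pairs such that
$$|U(\tau)|\le2m\cdot\nu\{e:e\text{ splits }\tau\}+\Delta\qquad\text{for every }\tau\in\mathcal T.\tag{11}$$

*Step 3: the cutting.* For each pair $e=\{i,j\}$, give weight $\nu(e)/2$ to each of $\{f_i<f_j\}$ and $\{f_j<f_i\}$. Put $\gamma=1/(2q)$, and apply Theorem B with $r=8m^\gamma$. We obtain $O(m^{\gamma d})$ cells. Each belongs to $\mathcal T$ and is split by pairs of total $\nu$-measure at most $2/r$. By (11),
$$|U(\tau)|\le\tfrac12m^{1-\gamma}+(2k)^{1/q}m^{1-2\gamma}\le m^{1-\gamma},$$
provided that $m_*$ is large enough. ∎

*Proof of Theorem C.* Put $m_j=n^{(1-\gamma)^j}$, and let $h$ be the first index with $m_h<m_*$. Then $h\le\gamma^{-1}\ln\ln n+O(1)$.

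Build a tree of depth $h$ in which each node at depth $j$ carries at most $m_j$ functions. The root carries all the functions. At a node of depth $j<h$, apply Lemma 7 to its functions with $m=m_j$. Create one child for each resulting cell $\tau$, carrying the functions of the node that are essential on $\tau$. The number of leaves is at most
$$\prod_{j<h}C_1\Big(\frac{m_j}{m_{j+1}}\Big)^d\le C_1^h\,n^d=O\big(n^d(\log n)^{(\ln C_1)/\gamma}\big).$$

The *region* of a leaf is the intersection of the $h$ cells on its path. These regions partition $\mathbb R^d$. For each leaf, apply Theorem A to the $h$ cells on its path together with the $O(1)$ sets $\{f_i<f_j\}$ for the functions it carries. Keep the resulting cells that lie in its region. There are $O((h+1)^d)$ of them, and their complexity depends only on $d$ and $b$.

On each such cell, the minimizers among the functions of the leaf are constant. Applying (U2) at each node on the way back to the root shows that the original $M_1,\dots,M_k$ are constant there. The total number of cells is $O(n^d\log^Cn)$.

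Finally, each cell is connected, so it lies in a single face of the overlay. This bounds the number of faces. ∎

## 6. Proof of Theorem D

We begin with functions. Fix a large constant $s$ and build a tree recursively. A node carrying $m\le ks$ functions is a leaf.

At any other node, draw a random sample of $O(s\log s)$ of its functions, and add one function from each nonempty class. By Theorem C, there is a partition into $s^d(\log s)^{O(1)}$ simple sets on which the sets of minimizers of the sample are constant. The existence of such a partition is a first-order statement of constant size. We can therefore find one in constant time by quantifier elimination and the choice of a sample point.

For each nonempty part $\tau$ and each nonempty class $l$, choose a sample minimizer $j_l$ on $\tau$. Say that an index $i$ of class $l$ *conflicts* with $\tau$ if $f_i\le f_{j_l}$ somewhere on $\tau$, but the two functions do not agree throughout $\tau$. The child for $\tau$ carries the indices $j_l$ and all conflicting indices.

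Every omitted function either exceeds $f_{j_l}$ throughout $\tau$ or agrees with it throughout $\tau$. So on $\tau$ the minimizers of the child are minimizers of the parent, and they determine all of them.

The conflicting indices form a range as in (F3), with parameters $\tau$ and the functions $f_{j_l}$. This range contains no sampled index. So, with probability at least $1/2$, every child carries at most $m/s+k\le2m/s$ functions. We test this in $O(m)$ time and resample if it fails. The expected time satisfies
$$T(m)\le s^d(\log s)^{O(1)}\,T(2m/s)+O_s(m).$$
For $s$ large enough, both the time and the size of the tree are $O(n^{d+\varepsilon/2})$. The depth is $O(\log n)$.

A query follows one path, in constant time per node, and compares the functions at the leaf. To obtain the partition, refine each leaf region as in Section 5, using (F2) in place of Theorem A. This costs a factor $(\log n)^{O(1)}$. The complexity of each individual set involved is independent of $s$, and hence so is that of the final cells.

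For arrangements, use Theorem A on the sample, and let each child carry the sets that cross its part. At a leaf, refine by the sets it carries. The analysis is the same. ∎

## 7. Consequences

**Sandwich regions.** Given $n$ functions $f_i,g_j$ of bounded complexity on $\mathbb R^d$, the region
$$\{(x,z):\max_jg_j(x)\le z\le\min_if_i(x)\}\subseteq\mathbb R^{d+1}$$
can be partitioned into $n^d(\log n)^{O(1)}$ cells crossed by none of the graphs. Here an undefined $g_j$ is read as $-\infty$.

To see this, apply Theorem C to the classes $\{f_i\}$ and $\{-g_j\}$. Over each cell, the region has a fixed floor and a fixed ceiling. Every graph either coincides there with one of them or misses the region. Now apply (F2).

For example, the non-vertical hyperplanes meeting each of $n$ compact convex sets of bounded complexity in $\mathbb R^{d+1}$ form such a region: each set confines the intercept between two functions of the slope.

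**Voronoi diagrams.** The Euclidean distance to a nonempty set of bounded complexity is a function of bounded complexity, by (F1). So the Voronoi diagram of $n$ such sites in $\mathbb R^d$ can be partitioned into $n^d(\log n)^{O(1)}$ cells. Exact nearest-site queries take $O(\log n)$ time after $O(n^{d+\varepsilon})$ expected preprocessing.

**Configuration spaces.** By Theorem A, a free space with $d$ degrees of freedom and $n$ constraints of bounded complexity can be partitioned into $O(n^d)$ cells.

Theorem C does better in the setting of [HSY], for any convex polygonal window
$$\{p\in\mathbb R^2:\langle v_l,p\rangle\le c_l,\ 1\le l\le k\}$$
with a fixed number $k$ of sides. Place a convex polytope with $n$ edges by a rotation $R$ and a translation $(w,z)\in\mathbb R^2\times\mathbb R$. For each edge $e$, put
$$f_{e,l}(R,z)=\min\{c_l-\langle v_l,p\rangle:(p,0)\in Re+(0,0,z)\},$$
with $\min\emptyset=+\infty$. A plane section of the polytope is the convex hull of its intersections with the edges. So the placement is free exactly when
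$$\langle v_l,w\rangle\le\min_ef_{e,l}(R,z)\qquad\text{for all }l.$$
Using quaternions, split the rotation group into four pieces parametrized by $\mathbb R^3,\mathbb R^2,\mathbb R^1$ and a point. On each piece, apply Theorem C in the at most four variables $(R,z)$. Over each resulting cell, the free placements form a set of bounded complexity. By (F2), the six-dimensional free space can be partitioned into $n^4(\log n)^{O(1)}$ cells.

We leave open whether a single face of an arbitrary arrangement in $\mathbb R^d$ can always be partitioned into $O(n^{d-1+\varepsilon})$ cells.
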